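\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Fs}{\mathbb{F}_p^{\times}}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\mathbf{n}}

\begin{document}

\title{On the distribution of modular inverses in arbitrary short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a large prime and $p\nmid b$. We prove that as $n$ runs over any interval of length $p^{2/5+\ep}$, the residues $an+b\overline n$ meet every interval of length $p^{1-\delta}$ modulo $p$. Weil's bound gives this only for intervals longer than $\sqrt p$. In particular, the modular hyperbola $xy\equiv b \pmod p$ meets every box with these side lengths, although such a box has area below $p^{7/5+\ep}$ and the classical threshold is $p^{3/2}$. The result follows from a power saving for suitably weighted incomplete Kloosterman sums. The proof combines the geometry of numbers, bilinear forms, and a counting argument for functions with restricted divided differences. As an application, every residue class is a sum of boundedly many inverses of elements of any interval of length $p^{2/5+\ep}$.
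\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. We write $e(z)=\exp(2\pi i z)$ and $e_p(z)=e(z/p)$, and denote by $\overline n$ the inverse of $n$ modulo $p$. An \emph{interval} is a set of consecutive integers. For $a\in\F$, $b\in \Fs$ and an interval $I$ with $|I|\le p$, Weil's bound implies that
\begin{equation}\label{PV}
\sum_{n\in I,\ p\nmid n} e_p(an+b\overline n)\ll \sqrt p\log p.
\end{equation}
Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKMRRS} showed that there is cancellation as soon as $|I|/\sqrt p\to\infty$. These results say nothing when $|I|\le \sqrt p$.

This threshold separates Kloosterman sums from cubic exponential sums in the work of Kowalski and Sawin \cite{KS} and of Lamzouri \cite{La} on partial sums. For the phase $n^3+an$, Weyl's method saves a power on all intervals longer than $p^{1/3+\ep}$. Lamzouri's upper bound for the distribution of the maximal partial sum depends on such a saving, and he singles out its analogue for $an+\overline n$, on all intervals of length close to $\sqrt p$, as the missing ingredient in the Kloosterman case \cite[(1.8)]{La}. Autissier, Bonolis and Lamzouri \cite{ABL} later settled the distribution problem by averaging over $a$ and $b$. This leaves open the behaviour of a given phase on a given short interval.

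Already for $a=0$ this is a classical problem. If $|I|,|J|\le p$, then by Weil's bound the number of solutions of
\begin{equation}\label{Hyp}
xy\equiv b \pmod p,\qquad x\in I,\quad y\in J,
\end{equation}
is $|I||J|/p+O(\sqrt p\log^2p)$. The logarithms are not needed for solubility (see Garaev \cite{Ga}), so that solutions exist once $|I||J|\geq Cp^{3/2}$. The problem of lowering the exponent $3/2$ is discussed by Heath-Brown \cite{HB} and by Shparlinski \cite[Section 3.1]{Sp2}. Browning and Haynes \cite{BH} and Baier \cite{Ba} treated smaller boxes on average over their position.

Much more is known if $I$ starts at the origin, since one can then factor the variable. Karatsuba \cite{Ka}, Korolev \cite{Ko}, and Bourgain and Garaev \cite{BG} handled initial intervals of length $p^{\ep}$ and shorter; see also \cite{GS}. For short intervals in arbitrary position, there are bounds for bilinear and multilinear sums \cite{Bo}, \cite{BG}. However, we know of no published result which prevents all the terms of \eqref{PV} from lying in one half-plane when $I$ is an arbitrary interval of length $p^{1/2-\ep}$.

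Our main result lowers the exponent $1/2$ to $2/5$ in this problem, with no exceptional intervals or coefficients.

\begin{thm}\label{Main}
Let $0<\ep<1/10$. There exists $\delta=\delta(\ep)>0$ such that the following holds for all sufficiently large primes $p$. Let $a\in\F$, $b\in\Fs$, and let $I$ and $J$ be any intervals with
$$|I|\geq p^{2/5+\ep}\quad\text{ and }\quad |J|\geq p^{1-\delta}.$$
Then there are $n\in I$ and $m\in J$ such that $p\nmid n$ and $an+b\overline n\equiv m\pmod p$.
\end{thm}

Taking $a=0$, we see that \eqref{Hyp} is soluble in every box of this shape, and the area need not exceed $p^{7/5+\ep}$. In the language of \cite{KS}, any $p^{2/5+\ep}$ consecutive steps of any Kloosterman path point in all directions, up to an angle $O(p^{-\delta})$.

We deduce Theorem \ref{Main} from a weighted form of the short sum estimate, in which one system of weights serves all the phases at once.

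\begin{thm}\label{Weights}
Let $0<\ep<1/10$. There exists $\delta=\delta(\ep)>0$ such that for every sufficiently large prime $p$ and every interval $I$ with $|I|\geq p^{2/5+\ep}$, there are weights $\lambda(n)\geq 0$ of total mass $1$, supported on $\{n\in I: p\nmid n\}$, for which
$$\left|\sum_{n}\lambda(n)\, e(\alpha n)\,e_p(b\overline n)\right|\leq p^{-\delta}\qquad\text{for all }\alpha\in\mathbb R \text{ and } b\in\Fs.$$
\end{thm}

\begin{rem}
In both theorems one can take $\delta=c\ep^8$ with an absolute constant $c>0$. The exponent $2/5$ can be replaced by $3/8$, unless the centre of $I$ is congruent to a fraction whose height lies in a specific range; see Propositions \ref{Large} and \ref{Small}.

Our weights have sparse support. Thus we do not prove the unweighted bound asked for in \cite{La}, nor an asymptotic formula for \eqref{Hyp}. The method also does not apply to square boxes.
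\end{rem}

Answering a question of Erd\H{o}s and Graham, Shparlinski \cite{Sp1} showed that every residue class is a sum of boundedly many inverses of positive integers up to $p^{\ep}$. For an arbitrary interval with $|I|<\sqrt p$, Bourgain and Garaev \cite[Corollary 1]{BG} proved that the sums of $k$ inverses occupy at least $|I|^{2k/(k+1)+o(1)}$ classes. When $|I|=p^{2/5+\ep}$ this bound is about $p^{4/5}$ for large $k$. We obtain all the classes.

\begin{cor}\label{EG}
Let $0<\ep<1/10$. There exists $k=k(\ep)$ such that for every sufficiently large prime $p$ and every interval $I$ with $|I|\geq p^{2/5+\ep}$, each element of $\F$ has the form $\overline{n}_1+\cdots+\overline{n}_k$ with $n_1,\dots,n_k\in I$.
\end{cor}

Recall that $n\in[1,p-1]$ is a \emph{Lehmer number} if $n$ and its inverse in $[1,p-1]$ have opposite parity. Shen \cite{Sh} recently counted these numbers in initial intervals slightly shorter than $\sqrt p$. Theorem \ref{Main} bounds all the gaps between them.

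\begin{cor}\label{Lehmer}
Let $0<\ep<1/10$. For all sufficiently large primes $p$, every interval $I\subset[1,p-1]$ with $|I|\geq p^{2/5+\ep}$ contains a Lehmer number.
\end{cor}

The plan of the paper is the following. In Section 2 we describe the strategy and deduce the above results from two propositions. Section 3 collects the estimates that we need for sums of reciprocals. In Section 4 we treat intervals of large height. Section 5 contains the argument on divided differences, which we apply in Section 6 to intervals of small height.

\section{Proof of Theorems \ref{Main} and \ref{Weights}: Strategy and key ingredients}

Throughout, $p$ is sufficiently large in terms of the fixed parameters $\ep$, $\gamma$ and $r$, and implied constants may depend on these parameters. The letter $c$ in $c\ep^8$ and similar expressions denotes a positive absolute constant. We write $[V]=\{1,\dots,V\}$. Fractions inside functions on $\F$ are computed in $\F$.

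We say that an interval $I$ is \emph{$\delta$-good} if there is a random variable $\n$ with values in $\{n\in I:p\nmid n\}$ such that
\begin{equation}\label{Good}
\left|\ex\, e(\alpha\n)e_p(b\overline{\n})\right|\le p^{-\delta}\qquad\text{for all }\alpha\in\mathbb R\text{ and } b\in\Fs.
\end{equation}
We construct $\n$ by finding a polynomial which takes its values in $I$ and factors modulo $p$. Which polynomials are available depends on the Diophantine properties of $I$.

For $n_0\in\mathbb Z$ and $1\le N\le \sqrt p$, let
$$I(n_0,N)=\{n\in\mathbb Z:|n-n_0|\le N\},\qquad \Lambda=\{(t,s)\in\mathbb Z^2: t\equiv n_0s \!\!\pmod p\}.$$
The lattice $\Lambda$ has covolume $p$. We define the \emph{height} of $I(n_0,N)$ by
$$R=\min_{(t,s)\in\Lambda\setminus\{0\}}\max\left(|t|/N,\ |s|\right).$$
Minkowski's theorem gives $R\le\sqrt{p/N}$. A nonzero vector with $s=0$ has $|t|/N\geq p/N$, so the minimum is attained at a vector with
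\begin{equation}\label{Short}
1\le s\le R\le \sqrt{p/N},\qquad |t|\le RN.
\end{equation}
For instance, an interval containing the origin has height $1$.

When $R$ is large, $I$ contains many families of integers of the shape $s(y_1+v)(y_2+w)$ modulo $p$, where $v$ and $w$ run over short ranges. Roughly $N^4/p$ different values of each $y_i$ occur, while only about $\sqrt p$ values can prevent cancellation in the corresponding bilinear sum. This leads to our first proposition.

\begin{pro}\label{Large}
Let $0<\ep<1/10$. If $p^{3/8+\ep}\le N\le\sqrt p$ and $R\geq p^{1+\ep}/N^2$, then $I(n_0,N)$ is $c\ep^3$-good.
\end{pro}

When $R$ is small, there are too few such families. On the other hand, there is then room for a product of three factors, and we may arrange that two of them have the same shift.

\begin{pro}\label{Small}
Let $0<\ep<1/10$. If $R^2p^{\ep}\le N\le \sqrt p$, then $I(n_0,N)$ is $c\ep^8$-good.
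\end{pro}

The key input for Proposition \ref{Small} is the following estimate, which holds for every shift $y$.

\begin{thm}\label{Key}
Let $0<\gamma<1$. For every sufficiently large prime $p$ there is a random pair $(v,v')$ of integers in $[1,p^{\gamma}]$ with the following property. Let $Z$ be a random element of $\F$ such that $\pr(Z=0)\le p^{-\gamma}$, and such that $\phi(\xi):=\ex\, e_p(\xi Z)$ is real and non-negative for all $\xi\in\F$. Let $y\in\F$ satisfy $y+u\neq0$ for all integers $1\le u\le p^{\gamma}$. Then
$$\ex_{v,v'}\ \phi\left(\frac1{(y+v)(y+v')}\right)\le p^{-c\gamma^8}.$$
\end{thm}

We now deduce the results of the introduction from the two propositions.

\begin{proof}[Proof of Theorem \ref{Weights}]
Put $N=p^{2/5+\ep/2}$. Then $I$ contains an interval $I(n_0,N)$. If its height satisfies $R\geq p^{1/5}$, then Proposition \ref{Large} applies with $\ep/2$ in place of $\ep$. If $R<p^{1/5}$, then Proposition \ref{Small} does. In both cases we take $\lambda(n)=\pr(\n=n)$.
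\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Theorem \ref{Weights} there is a random $\n\in I$ satisfying \eqref{Good}. Put $K=\lfloor p^{1-\delta}\rfloor+1$ and suppose that $|J|\geq 2K$. For a suitable integer $m_0$, the function
$$g(z)=\left|\{(i,j)\in[K]^2: z\equiv m_0+i+j \!\!\pmod p\}\right|$$
is supported on the image of $J$ in $\F$. Write $g(z)=p^{-1}\sum_{\xi\in\F}\widehat g(\xi)e_p(\xi z)$. Then $\widehat g(0)=K^2$, and $\sum_{\xi}|\widehat g(\xi)|=pK$ by Parseval's identity. Hence
$$\ex\, g(a\n+b\overline\n)\geq K^2/p-Kp^{-\delta}>0.$$
This proves the theorem, with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{EG} and \ref{Lehmer}]
Let $k>1/\delta$, and let $\n_1,\dots,\n_k$ be independent copies of $\n$. By orthogonality and \eqref{Good}, for every $z\in\F$ we have
$$\pr(\overline\n_1+\cdots+\overline\n_k=z)\geq p^{-1}-p^{-k\delta}>0.$$
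This proves Corollary \ref{EG}. Next, Theorem \ref{Main} with $\ep/2$ in place of $\ep$ gives integers $x,y$ with $2x\in I$, $0\le y\le(p-3)/2$ and $x(y+(p+1)/2)\equiv\overline4 \pmod p$. Then $2x(2y+1)\equiv1 \pmod p$, so $2x$ is a Lehmer number.
\end{proof}

\section{Sums of reciprocals and bilinear forms}

The three lemmas of this section are essentially known, and we include their short proofs. Lemmas \ref{Holder} and \ref{Kar} are forms of Karatsuba's method \cite{Ka}; see also \cite{Bo} and \cite{BG}. The root counting of Lemma \ref{Roots} goes back to Friedlander and Iwaniec \cite{FI}, and is used in \cite{Bo} and \cite[Section 3]{BG}.

For a non-empty set $\mathcal V\subset[V]$ and a function $f:\mathcal V\to\F$, we put
$$E_k(f)=\pr\big(f(v_1)+\cdots+f(v_k)=f(v_{k+1})+\cdots+f(v_{2k})\big),$$
where the $v_i$ are independent and uniform in $\mathcal V$.

\begin{lem}\label{Holder}
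Let $f,g:\mathcal V\to\F$, $\xi\in\Fs$ and $k\geq1$. Let $Q(v,w)$ be a real polynomial of degree at most one in each variable, and put
$$S=\ex_{v,w\in\mathcal V}\ e(Q(v,w))\,e_p(\xi f(v)g(w)).$$
Then $|S|^{k^2}\le kV\big(pE_k(f)E_k(g)\big)^{1/2}$. If $Q=0$, the factor $kV$ may be omitted.
\end{lem}

\begin{proof}
Let $\theta$ be the coefficient of $vw$ in $Q$. For $\mathbf v\in\mathcal V^k$, write $\sigma(\mathbf v)=\sum v_i$, $F(\mathbf v)=\sum f(v_i)$ and $G(\mathbf v)=\sum g(v_i)$. We apply H\"older's inequality in $v$ and expand the $k$-th power of the average over $w$. This gives
$$|S|^k\le \ex_{\mathbf w}\left|\ex_v\ \alpha(v)\,e(\theta v\sigma(\mathbf w))\,e_p(\xi f(v)G(\mathbf w))\right|$$
for some $\alpha(v)$ of modulus $1$. A second application, in $\mathbf w$, gives
$$|S|^{k^2}\le \left|\ex_{\mathbf v,\mathbf w}\ \alpha(\mathbf v)\beta(\mathbf w)\,e(\theta\sigma(\mathbf v)\sigma(\mathbf w))\,e_p(\xi F(\mathbf v)G(\mathbf w))\right|,$$
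with $|\alpha(\mathbf v)|=|\beta(\mathbf w)|=1$. If $\theta\neq0$, we split this average into at most $kV$ parts according to the value of $\sigma(\mathbf v)$. Each part has the form $\sum_{x,z\in\F}A(x)B(z)e_p(\xi xz)$, where $|A(x)|\le\pr(F=x)$ and $|B(z)|\le\pr(G=z)$. By the Cauchy--Schwarz inequality and Parseval's identity, its modulus is at most
$$\sqrt p\,\|A\|_2\|B\|_2\le\big(pE_k(f)E_k(g)\big)^{1/2}.\qedhere$$
\end{proof}

\begin{lem}\label{Roots}
Let $k,V<p$ be positive integers. For all but at most $k!V^k$ tuples $(v_1,\dots,v_{2k})\in[V]^{2k}$, the equation
$$\sum_{i=1}^k\left(\frac1{y+v_i}-\frac1{y+v_{k+i}}\right)=0$$
has at most $2k$ solutions $y\in\F\setminus\{-v_1,\dots,-v_{2k}\}$.
\end{lem}

\begin{proof}
We exclude the tuples whose second half is a permutation of the first. For the others, the left hand side equals $\sum_v m_v/(y+v)$, where the integers $m_v$ satisfy $|m_v|\le k<p$ and are not all zero. This rational function has a pole, so it is nonzero, and its numerator has degree less than $2k$.
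\end{proof}

\begin{lem}\label{Kar}
Let $r\geq2$ be a fixed integer, put $H=\frac14p^{1/(2r-1)}$, and let $\mathcal P$ be the set of primes in $(H,2H]$. Then for all $\xi\in\Fs$ we have
$$\left|\ex_{\ell,\ell'\in\mathcal P}\ e_p\left(\frac{\xi}{\ell\ell'}\right)\right|\le p^{-1/(4r^3)}.$$
\end{lem}

\begin{proof}
Suppose that $\sum_{i\le r}(1/\ell_i-1/\ell_{r+i})=0$ in $\F$, with $\ell_i\in\mathcal P$. Multiplying by $\ell_1\cdots\ell_{2r}$, we obtain a multiple of $p$ of absolute value at most $r(2H)^{2r-1}<p$. Hence the equation holds in $\mathbb Q$. Since the $\ell_i$ are primes exceeding $r$, the second half of the tuple is a permutation of the first. Therefore, for $f(\ell)=1/\ell$,
$$E_r(f)\le r!\,|\mathcal P|^{-r}\le p^{-1/2-1/(4r)},$$
because $|\mathcal P|\gg H/\log p$ and $r/(2r-1)>1/2+1/(4r)$. The result follows from Lemma \ref{Holder} with $k=r$ and $Q=0$.
\end{proof}

\section{Intervals of large height: proof of Proposition \ref{Large}}

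We put
$$V=\lfloor p^{\ep/8}\rfloor,\qquad k=\lceil 9/\ep\rceil,\qquad U=\frac{N}{8V^2}.$$
Then $V^k\geq p$, $U\geq Np^{-\ep/4}/8$ and $4U^2<p$. We call $y\in\F$ \emph{regular} if $y+v\ne0$ for all $v\in[V]$, and if the function $f_y(v)=1/(y+v)$ on $[V]$ satisfies
$$E_k(f_y)\le p^{-1/2-\ep}.$$
By Lemma \ref{Roots}, the sum of $E_k(f_y)$ over all $y\notin-[V]$ is at most $p\,k!V^{-k}+2k\ll1$. Consequently
\begin{equation}\label{Irregular}
|\{y\in\F: y\text{ is not regular}\}|\ll p^{1/2+\ep}.
\end{equation}

The hypothesis on the height is used only in the following count.

\begin{lem}\label{Lattice}
Let $\mathcal S$ be the set of $(t,s)\in\Lambda$ with $|t|\le U^2$, $U/2\le s\le U$ and $\gcd(t,s)=1$. Under the assumptions of Proposition \ref{Large}, we have $|\mathcal S|\geq U^3/(4p)$.
\end{lem}

\begin{proof}
Let $\Lambda'$ be the image of $\Lambda$ under $(t,s)\mapsto(t/U^2,s/U)$. It has covolume $p/U^3$. Put $D=U/R$. Since $U\le N$, every nonzero vector of $\Lambda'$ has supremum norm at least $1/D$. We have $U\geq p^{3/8}$, and $p^{1+\ep}/N^2\le R\le p^{5/16}$ by \eqref{Short}. Hence
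\begin{equation}\label{SizeD}
1\le D\le UN^2p^{-1-\ep}\ll U^3p^{-1-\ep/2}.
\end{equation}

Let $\mathcal D=[-1,1]\times[1/2,1]$, and let $1\le d\le D$ be an integer. In the coordinates given by a reduced basis of $d\Lambda'$, the set $\mathcal D$ is convex, with area $U^3/(pd^2)$ and diameter $O(D/d)$. Thus
$$|d\Lambda'\cap\mathcal D|=\frac{U^3}{pd^2}+O\left(\frac Dd\right).$$
For $d>D$ the intersection is empty. By M\"obius inversion, the number of primitive vectors of $\Lambda'$ in $\mathcal D$ is
$$\frac{U^3}{p}\sum_{d\le D}\frac{\mu(d)}{d^2}+O(D\log p)\geq\frac{U^3}{4p},$$
where we used \eqref{SizeD} and $\sum_{d\le D}\mu(d)/d^2\geq2-\zeta(2)>1/3$.

Finally, if $(t,s)\in\Lambda$ with $0<s<p$ and $d$ divides both $t$ and $s$, then $(t/d,s/d)\in\Lambda$. So the primitive vectors that we have counted satisfy $\gcd(t,s)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Large}]
Consider the triples $(t,s,u_1)$ where $(t,s)\in\mathcal S$ and $u_1$ is a prime in $(U,2U]$. By Lemma \ref{Lattice}, their number is
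\begin{equation}\label{Triples}
\gg \frac{U^4}{p\log p}\gg\frac{p^{1/2+3\ep}}{\log p}.
\end{equation}
Since $u_1>s$, for each triple there is a unique $j\in[u_1]$ such that $u_1$ divides $t+sj$. We write
$$t+sj=u_1u_2,\qquad y_1=u_1/s\in\F,\qquad y_2=u_2/s\in\F.$$
Then $|u_2|\le U^2/u_1+s\le2U$. Moreover $\gcd(u_1u_2,s)=\gcd(t,s)=1$.

We claim that each value of $y_1$ arises from at most one triple, and each value of $y_2$ from at most two. Indeed, let $i\in\{1,2\}$, and suppose that two triples give $u_i/s=u_i'/s'$ in $\F$. As $|u_is'-u_i's|\le4U^2<p$, the fractions are equal in $\mathbb Q$. They are in lowest terms, so $u_i=u_i'$ and $s=s'$. Then $t\equiv t'\pmod p$ and $|t-t'|\le2U^2$, whence $t=t'$. This settles the case $i=1$. If $i=2$, the congruence $u_1u_2\equiv t\pmod s$ determines $u_1$ modulo $s\geq U/2$, which leaves at most two choices.

Comparing \eqref{Irregular} with \eqref{Triples}, we find a triple for which $y_1$ and $y_2$ are both regular. We fix it and define
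$$\n=n_0+j+u_2v+u_1w+svw,$$
where $v$ and $w$ are independent and uniform in $[V]$. Then
$$|\n-n_0|\le2U+4UV+UV^2\le N.$$
Since $sn_0\equiv t\pmod p$, we have $s\n\equiv(u_1+sv)(u_2+sw) \pmod p$. In other words
$$\n=s(y_1+v)(y_2+w)\neq0\quad\text{in }\F.$$
For $\alpha\in\mathbb R$ and $b\in\Fs$, Lemma \ref{Holder} with $Q=\alpha\n$ and $\xi=b/s$ now gives
$$\left|\ex\, e(\alpha\n)e_p(b\overline\n)\right|^{k^2}\le kVp^{-\ep}\le p^{-\ep/2}.$$
Thus $I(n_0,N)$ is $\ep/(2k^2)$-good.
\end{proof}

\section{Functions with restricted divided differences: proof of Theorem \ref{Key}}

Put $f(u)=1/(y+u)$. The proof starts from the identity
\begin{equation}\label{Divided}
f(u)f(u')=\frac{f(u)-f(u')}{u'-u}\qquad(u\ne u').
\end{equation}

We first explain the idea informally. Think of $\phi$ as the indicator function of a sparse set $\Omega$ that is closed under addition. If the theorem fails, then the divided differences of $f$ lie in $\Omega$, and so do those of any sum of translates of $f$. By Lemma \ref{Kar}, a nonzero $\xi$ seldom satisfies $\xi/h\in\Omega$. Hence a function with this property is determined by a bounded number of its values, and there are only $p^{O(1)}$ such functions. But the translates of $f$ have distinct poles, so their $k$-fold sums are too numerous when $k$ is large. This is analogous to the theorem of Hall \cite{Ha} that a slowly growing integer sequence whose divided differences are integers is a polynomial. In the proof below, H\"older's inequality takes the place of closure under addition.

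\subsection*{The random pair}
Let
$$r=\lceil1/\gamma\rceil+1,\qquad m=10r^3,\qquad k=2mr.$$
Let $H$ and $\mathcal P$ be as in Lemma \ref{Kar}, and put
$$\mathcal H=\{\ell\ell':\ell,\ell'\in\mathcal P\},\qquad L=\lceil4H^2\rceil.$$
Since $1/r<2/(2r-1)<\gamma$, we have
\begin{equation}\label{SizeL}
p^{1/r}\le L\le p^{\gamma}/4,\qquad \mathcal H\subset[L],\qquad L/\log^2p\ll|\mathcal P|^2\le L.
\end{equation}
In particular, $f$ is defined on $[4L]$. We choose $v$ uniformly among the integers in $(L,2L]$, and put $v'=v+\ell\ell'$, where $\ell$ and $\ell'$ are uniform in $\mathcal P$ and the three choices are independent.

Define $F(u,u')=\phi(f(u)f(u'))$ if $L<u\le2L$ and $u'-u\in\mathcal H$, and $F(u,u')=0$ for all other pairs of integers. Then $0\le F\le1$, and $F$ is supported in $(L,3L]^2$. Let
$$\beta=\frac1{9L^2}\sum_{u,u'}F(u,u').$$
Each element of $\mathcal H$ has at most two representations as $\ell\ell'$, so \eqref{SizeL} gives
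\begin{equation}\label{Beta}
\ex_{v,v'}\,\phi(f(v)f(v'))\le\frac{18L}{|\mathcal P|^2}\,\beta\ll\beta\log^2p.
\end{equation}
It therefore suffices to bound $\beta$.

\subsection*{Translates of a fixed configuration}
Let
$$\mathbf x=(x_1,\dots,x_m,x_1',\dots,x_k')$$
be uniform in $[3L]^{m+k}$. For each $\tau\in[L]$ the set $[3L]+\tau$ contains all integers in $(L,3L]$, so the average of $F(x+\tau,x'+\tau)$ over $x,x'\in[3L]$ equals $\beta$. Two applications of Jensen's inequality, as in the usual count of complete bipartite subgraphs, give
\begin{equation}\label{Jensen}
\begin{aligned}
\ex_{\mathbf x}\prod_{i=1}^k\prod_{j=1}^mF(x_j+\tau,x_i'+\tau)
&=\ex_{x_1,\dots,x_m}\Big(\ex_{x'}\prod_{j=1}^mF(x_j+\tau,x'+\tau)\Big)^k\\
&\geq\Big(\ex_{x'}\big(\ex_xF(x+\tau,x'+\tau)\big)^m\Big)^k\geq\beta^{mk}.
\end{aligned}
\end{equation}

We call $\mathbf x$ \emph{admissible} if $h_{ij}:=x_i'-x_j\in\mathcal H$ for all $i$ and $j$. Only admissible tuples contribute to \eqref{Jensen}. For such a tuple, and for $\mathbf z=(z_1,\dots,z_m,z_1',\dots,z_k')\in\F^{m+k}$, we put
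$$W_{\mathbf x}(\mathbf z)=\prod_{i=1}^k\prod_{j=1}^m\phi\left(\frac{z_j-z_i'}{h_{ij}}\right)\in[0,1].$$
We also put
$$\mathbf f(\tau)=\big(f(x_1+\tau),\dots,f(x_m+\tau),f(x_1'+\tau),\dots,f(x_k'+\tau)\big)$$
and $M(\mathbf x)=\ex_{\tau\in[L]}W_{\mathbf x}(\mathbf f(\tau))$. If $\mathbf x$ is not admissible, we set $M(\mathbf x)=0$. Averaging \eqref{Jensen} over $\tau$ and using \eqref{Divided}, we obtain
\begin{equation}\label{Lower}
\beta^{mk}\le\ex_{\mathbf x}M(\mathbf x).
\end{equation}
The point is that $W_{\mathbf x}$ does not depend on $\tau$. The next lemma shows that its total mass is usually small.

\begin{lem}\label{Few}
There is a set $\mathcal E\subset[3L]^{m+k}$ with $\pr(\mathbf x\in\mathcal E)\le k/p$, such that for every admissible $\mathbf x\notin\mathcal E$ we have
$$\sum_{\mathbf z\in\F^{m+k}}W_{\mathbf x}(\mathbf z)\le2^kp^m.$$
\end{lem}

\begin{proof}
For $1\le i\le k$, let
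$$D_i=\sum_{\xi\in\Fs}\prod_{j=1}^m\phi(\xi/h_{ij})$$
if $h_{i1},\dots,h_{im}\in\mathcal H$, and let $D_i=0$ otherwise. Note that $D_i\geq0$.

Suppose that $\mathbf x$ is admissible, and let $Z_1,\dots,Z_m$ be independent copies of $Z$. For any $z_1,\dots,z_m\in\F$, the definition of $\phi$ and orthogonality give
\begin{align*}
\sum_{z'\in\F}\prod_{j=1}^m\phi\left(\frac{z_j-z'}{h_{ij}}\right)
&=\ex\ e_p\Big(\sum_j\frac{z_jZ_j}{h_{ij}}\Big)\sum_{z'\in\F}e_p\Big(-z'\sum_j\frac{Z_j}{h_{ij}}\Big)\\
&\le p\cdot\pr\Big(\sum_j\frac{Z_j}{h_{ij}}=0\Big)=1+D_i.
\end{align*}
Summing first over $z_1',\dots,z_k'$ and then over $z_1,\dots,z_m$, we deduce that
$$\sum_{\mathbf z}W_{\mathbf x}(\mathbf z)\le p^m\prod_{i=1}^k(1+D_i).$$
Hence we may take for $\mathcal E$ the set of $\mathbf x$ such that $D_i>1$ for some $i$.

It remains to bound the probability of $\mathcal E$. For $\xi\in\Fs$, the non-negativity of $\phi$, \eqref{SizeL} and Lemma \ref{Kar} show that
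\begin{align*}
\frac1{3L}\sum_{h\in\mathcal H}\phi(\xi/h)
&\le\ex_{\ell,\ell'\in\mathcal P}\,\phi\left(\frac{\xi}{\ell\ell'}\right)
=\ex_Z\,\ex_{\ell,\ell'\in\mathcal P}\,e_p\left(\frac{\xi Z}{\ell\ell'}\right)\\
&\le p^{-\gamma}+p^{-1/(4r^3)}\le p^{-1/(5r^3)}.
\end{align*}
Given $x_i'$, the variables $h_{i1},\dots,h_{im}$ are independent, and each takes any given value with probability at most $1/(3L)$. Therefore
$$\ex\, D_i\le p\cdot p^{-m/(5r^3)}=1/p.$$
Markov's inequality completes the proof.
\end{proof}

Next, we show that sums of translates of $f$ are too spread out to give much weight to a function of small mass.

\begin{lem}\label{Many}
There is a function $q(\mathbf x)\geq0$ with $\ex_{\mathbf x}\,q(\mathbf x)\ll L^{-k}$, such that for every admissible $\mathbf x$ we have
$$M(\mathbf x)^{2k}\le q(\mathbf x)\sum_{\mathbf z\in\F^{m+k}}W_{\mathbf x}(\mathbf z).$$
\end{lem}

\begin{proof}
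For any $\mathbf x$, let $\tau_1,\dots,\tau_{2k}$ be independent and uniform in $[L]$, and put
$$\mathbf A=\sum_{l=1}^k\big(\mathbf f(\tau_l)-\mathbf f(\tau_{k+l})\big),\qquad q(\mathbf x)=\pr(\mathbf A=0).$$
If $\mathbf A=0$, then each of $y+x_1',\dots,y+x_k'$ solves the equation of Lemma \ref{Roots} attached to $(\tau_1,\dots,\tau_{2k})$. We fix the $\tau_l$ and average over the independent variables $x_i'$. That lemma then gives
$$\ex_{\mathbf x}\,q(\mathbf x)\le\frac{k!}{L^k}+\left(\frac{2k}{3L}\right)^k\ll L^{-k}.$$

Now let $\mathbf x$ be admissible. Let $Z_{ij}$ be independent copies of $Z$, and consider the random linear form
$$\Psi(\mathbf z)=\sum_{i,j}Z_{ij}\,\frac{z_j-z_i'}{h_{ij}}.$$
Then $W_{\mathbf x}(\mathbf z)=\ex_{\Psi}\,e_p(\Psi(\mathbf z))$. By H\"older's inequality,
$$M(\mathbf x)^{2k}\le\ex_{\Psi}\left|\ex_{\tau}\,e_p\big(\Psi(\mathbf f(\tau))\big)\right|^{2k}=\sum_{\mathbf z}\pr(\mathbf A=\mathbf z)\,W_{\mathbf x}(\mathbf z).$$
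Since $\mathbf A$ is the difference of two independent and identically distributed vectors, the Cauchy--Schwarz inequality gives $\pr(\mathbf A=\mathbf z)\le q(\mathbf x)$ for all $\mathbf z$. As $W_{\mathbf x}\geq0$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Key}]
In \eqref{Lower}, we use the bound $M(\mathbf x)\le1$ on $\mathcal E$, and Lemmas \ref{Few} and \ref{Many} elsewhere. By Jensen's inequality,
$$\beta^{mk}\le\frac kp+\big(2^kp^m\,\ex_{\mathbf x}\,q(\mathbf x)\big)^{1/(2k)}\ll\frac1p+\big(p^mL^{-k}\big)^{1/(2k)}.$$
By \eqref{SizeL} we have $L^k\geq p^{2m}$, so the right hand side is $\ll p^{-m/(2k)}=p^{-1/(4r)}$. Since $mk=200r^7$, we conclude that $\beta\ll p^{-1/(800r^8)}$. Inserting this bound in \eqref{Beta} gives
$$\ex_{v,v'}\,\phi(f(v)f(v'))\le p^{-1/(1000r^8)}.$$
This proves the theorem, because $r\le3/\gamma$.
\end{proof}

\section{Intervals of small height: proof of Proposition \ref{Small}}

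We put $V=\lfloor p^{\ep/4}\rfloor$. The third factor of our product supplies the random variable $Z$ in Theorem \ref{Key}, as follows.

\begin{lem}\label{Third}
Let $z\in\F$ satisfy $z+w\ne0$ for all $w\in[V]$, and let $b'\in\Fs$. There is a random element $Z$ of $\F$ with $\pr(Z=0)\le6/V$, such that $\phi(\xi)=\ex\,e_p(\xi Z)$ is real and
$$\left|\ex_{w\in[V]}\ e(\theta w)\,e_p\left(\frac{b'\xi}{z+w}\right)\right|^4\le2\phi(\xi)\qquad\text{for all }\xi\in\F\text{ and }\theta\in\mathbb R.$$
\end{lem}

\begin{proof}
Let $T$ be the number of solutions of $w_1+w_2=w_3+w_4$ in $[V]^4$, so that $V^3/2\le T\le V^3$. We choose a solution uniformly at random, and put
$$Z=b'\left(\frac1{z+w_1}+\frac1{z+w_2}-\frac1{z+w_3}-\frac1{z+w_4}\right).$$
If $Z=0$, then either $2z+w_1+w_2=0$ in $\F$, or
$$(z+w_1)(z+w_2)=(z+w_3)(z+w_4).$$
The first case accounts for at most $V^2$ solutions. In the second case $\{w_1,w_2\}=\{w_3,w_4\}$, which accounts for at most $2V^2$. Hence $\pr(Z=0)\le6/V$.

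Let $g(w)=e_p(b'\xi/(z+w))$ for $w\in[V]$ and $g(w)=0$ otherwise, and put $C(d)=\sum_wg(w+d)\overline{g(w)}$, where the bar denotes complex conjugation. Then $\sum_d|C(d)|^2=T\phi(\xi)$, and therefore
$$\Big|\sum_we(\theta w)g(w)\Big|^4\le\Big(\sum_{|d|<V}|C(d)|\Big)^2\le2VT\phi(\xi)\le2V^4\phi(\xi).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{Small}]
Let $(t,s)\in\Lambda$ satisfy \eqref{Short}. We choose an integer $u_1\equiv1\pmod s$ with
$$6RV\le u_1\le7RV.$$
Then $0<u_1+sv\le8RV<p$ for all $v\in[V]$.

Next, let $u_0\equiv t\pmod s$ be an integer within distance $s$ of $t/u_1^2$. At most one of the integers $u_0+sw$ with $w\in[2V]$ is divisible by $p$. Hence, for one of the two choices $u_2\in\{u_0,u_0+sV\}$, we have
$$p\nmid u_2+sw\quad\text{and}\quad\left|u_2+sw-t/u_1^2\right|\le3sV\qquad\text{for all }w\in[V].$$

For $v,v',w\in[V]$, put
$$\Pi=(u_1+sv)(u_1+sv')(u_2+sw),\qquad n(v,v',w)=n_0+\frac{\Pi-t}{s}.$$
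This is an integer, since $\Pi\equiv t\pmod s$. As $sV\le u_1$, we have
$$|(u_1+sv)(u_1+sv')-u_1^2|\le3u_1sV.$$
It follows that
\begin{align*}
\frac{|\Pi-t|}{s}&\le3u_1^2V+3u_1V\left(\frac{|t|}{u_1^2}+3sV\right)\\
&\le12u_1^2V+\frac{3VRN}{u_1}\le588R^2V^3+\frac N2\le N,
\end{align*}
by the assumption $R^2p^{\ep}\le N$. Thus $n(v,v',w)\in I(n_0,N)$. Furthermore $s\,n(v,v',w)\equiv\Pi\pmod p$. Writing $y=u_1/s$ and $z=u_2/s$ in $\F$, we get
$$n(v,v',w)=s^2(y+v)(y+v')(z+w)\ne0\quad\text{in }\F.$$

Let $(v,v')$ be the random pair of Theorem \ref{Key} with $\gamma=\ep/5$, and note that $p^{\gamma}\le V/6$. Let $w$ be uniform in $[V]$ and independent of this pair, and put $\n=n(v,v',w)$.

Given $\alpha\in\mathbb R$ and $b\in\Fs$, let $Z$ and $\phi$ be as in Lemma \ref{Third} with $b'=b/s^2$. Then $\phi\geq0$ and $\pr(Z=0)\le p^{-\gamma}$. For fixed $v$ and $v'$, the phase $\alpha\n$ is a polynomial of degree at most one in $w$. Therefore, Lemma \ref{Third}, H\"older's inequality and Theorem \ref{Key} give
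$$\left|\ex\,e(\alpha\n)e_p(b\overline\n)\right|^4\le2\,\ex_{v,v'}\,\phi\left(\frac1{(y+v)(y+v')}\right)\le2p^{-c\gamma^8}.$$
Hence $I(n_0,N)$ is $c\ep^8$-good, for a smaller absolute constant $c>0$.
\end{proof}

\end{document}
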